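\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_{2}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\grt}{\mathfrak{grt}_{1}}
\newcommand{\dmr}{\mathfrak{dmr}_{0}}
\newcommand{\krv}{\mathfrak{krv}_{2}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Zf}{\mathcal{Z}^{f}}
\newcommand{\Zm}{\mathcal{Z}^{\mathfrak{m}}}
\newcommand{\bD}{\overline{\Delta}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}

\begin{document}

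\title[A growth gap and its applications]
{A growth gap above the Grothendieck--Teichm\"uller Lie algebra and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a graded Lie algebra of special derivations which strictly contains
the Grothendieck--Teichm\"uller Lie algebra has a strictly larger exponential growth rate.
Consequently, either the extended double shuffle relations give all relations
among motivic multiple zeta values in every weight,
or they miss the predicted dimension by an exponential factor in every large weight.
A similar alternative holds for the Kashiwara--Vergne Lie algebra.
\end{abstract}
\maketitle


\section{Introduction}

In this article we show that the Grothendieck--Teichm\"uller Lie algebra $\grt$
is maximal among the Lie algebras of special derivations having its growth rate.
It follows that the motivic form of the conjecture of Ihara, Kaneko and Zagier \cite{IKZ}
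and the conjecture of Alekseev and Torossian \cite{AT}
are each equivalent to an asymptotic upper bound.

For positive integers $k_{1}, \ldots , k_{r}$ with $k_{1}\ge 2$, the real number
\begin{align*}
\zeta(k_{1}, \ldots , k_{r})=\sum_{m_{1}>\cdots >m_{r}\ge 1}m_{1}^{-k_{1}}\cdots m_{r}^{-k_{r}}
\end{align*}
is called a \textit{multiple zeta value} (MZV) of weight $k_{1}+\cdots +k_{r}$.
It is conjectured in \cite{IKZ} that the extended double shuffle relations imply all relations among MZVs.
Let $\Zf=\bigoplus_{k}\Zf_{k}$ be the graded $\Q$-algebra defined by these relations.
It surjects onto the algebra $\Zm$ of motivic MZVs,
and Brown \cite{Brown} proves that $\dim \Zm_{k}=d_{k}$, where
\begin{align*}
\sum_{k\ge 0}d_{k}t^{k}=\frac{1}{1-t^{2}-t^{3}}.
\end{align*}
Thus the motivic form of the conjecture states that
\begin{align}
\dim \Zf_{k}=d_{k} \qquad (k\ge 0).
\label{eq:IKZ}
\end{align}
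The numbers $d_{k}$ grow like $\rho^{k}$, where $\rho=1.3247\ldots$ is the real root of $X^{3}=X+1$.

Racinet \cite{Racinet} reduces \eqref{eq:IKZ} to a question on the double shuffle Lie algebra $\dmr$.
By the results of Furusho \cite{Furusho}, Enriquez and Furusho \cite{EF} and Schneps \cite{Schneps}
there are inclusions of graded Lie algebras
\begin{align}
\grt \subset \dmr \subset \krv \subset \fs.
\label{eq:chain}
\end{align}
Here $\krv$ is the Kashiwara--Vergne Lie algebra and $\fs$ is the Lie algebra of special derivations
in two variables, both taken without their part of weight one.
Alekseev and Torossian \cite{AT} conjecture that $\grt=\krv$.
The Deligne--Drinfeld conjecture, which says that $\grt$ is free on one generator
in each odd weight at least three, was recently proved by OpenAI \cite{OpenAI}
(see \cite{Willwacher, ES} for simplified proofs).
Hence \eqref{eq:IKZ} is equivalent to $\grt=\dmr$.
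Naef and Willwacher \cite{NW} have verified $\grt=\krv$ up to weight $29$.
In general it is not even known whether the duality relation holds in $\Zf$
(see Kawamura and Maesaka \cite{KM}).

Our main result (Theorem \ref{thm:gap}) states that
\begin{align}
\liminf_{k\to\infty}\,\left(\dim U(\fh)_{k}\right)^{1/k}>\rho
\label{eq:gap}
\end{align}
for every graded Lie algebra $\fh$ with $\grt\subsetneq\fh\subset\fs$,
where $U(\fh)$ is the universal enveloping algebra.
Therefore \eqref{eq:IKZ} holds in all weights as soon as
$\dim\Zf_{k}\le \rho^{k+o(k)}$ along some infinite sequence of weights.
We do not prove this bound, and the two conjectures themselves remain open.
What we prove is that neither of them can fail by a subexponential amount.

The inequality \eqref{eq:gap} is not a formal consequence of the freeness of $\grt$.
Indeed $\grt$ is isomorphic to an ideal of codimension one
in the free Lie algebra on two generators of weights $2$ and $3$,
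and it is also contained in the current algebra $\grt\otimes\Q[s]$ with $s$ of weight $2$.
Both have growth rate $\rho$.
The task is to show that nothing of this kind occurs inside $\fs$.

We use the reduction modulo $2$ and the filtration introduced in \cite{OpenAI},
in the form given by Enriquez and Schneps \cite{ES}.
These papers determine the initial forms of the elements of $\grt$.
Starting from one further initial form, we construct a free subalgebra of $U(\fh)$
such that the generating series of its generators diverges at $\rho^{-1}$.
The passage from divergence to a strict inequality is borrowed from the theory of discrete groups,
where it is used by Dal'bo, Otal and Peign\'e \cite{DOP} to separate critical exponents.

Section \ref{sec:mod2} describes the Ihara bracket on initial forms modulo $2$.
The growth gap is established in Section \ref{sec:gap}.
Section \ref{sec:appl} contains the applications to the double shuffle relations
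and to the Kashiwara--Vergne Lie algebra.


\section{The Ihara bracket modulo two}\label{sec:mod2}

\subsection{Preliminaries}

For $R=\Z, \Q$ or $\F$, let $\ff_{R}\subset R\langle x, y\rangle$ be the free Lie algebra on $x$ and $y$.
The degree in $x$ and $y$ is called the \textit{weight}.
The $\Z$-module $\ff_{\Z}$ is free and $\ff_{R}=\ff_{\Z}\otimes R$.
Besides Lazard elimination and Witt's formula,
we use two standard properties of free Lie algebras over a field (see \cite{Reutenauer}).
\begin{enumerate}
\item[(F1)] An element which commutes with a free generator is a multiple of it.
\item[(F2)] If a letter occurs in a Lie polynomial, then some word of the polynomial begins with this letter.
\end{enumerate}
The second one holds because the smallest word of a multihomogeneous Lie polynomial is a Lyndon word,
for any ordering of the letters.

For $\psi\in\ff_{R}$ let $\partial_{\psi}$ be the derivation of $R\langle x, y\rangle$ given by
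$\partial_{\psi}(x)=[x, \psi]$ and $\partial_{\psi}(y)=0$, and put
\begin{align*}
s_{\psi}(w)=\partial_{\psi}(w)+\psi w, \qquad
\{\psi, \varphi\}=s_{\psi}(\varphi)-s_{\varphi}(\psi).
\end{align*}
Up to a sign convention, $\{\ ,\ \}$ is the \textit{Ihara bracket}.
We have $[s_{\psi}, s_{\varphi}]=s_{\{\psi, \varphi\}}$.
Let $\fs\subset\ff_{\Q}$ be spanned by the homogeneous $\psi$ of weight at least $3$ such that
\begin{align}
[x, \psi]=[x+y, \psi'] \quad \hbox{for some $\psi'\in\ff_{\Q}$}.
\label{eq:special}
\end{align}
It is a Lie algebra under the Ihara bracket.
After a linear change of variables it is the Lie algebra of special derivations
appearing in \eqref{eq:chain} (see \cite{EF, KM}).
It contains the space $\grt$ of solutions to the pentagon equation of weight at least $3$ \cite{Drinfeld}.

Until the end of Section \ref{sec:gap} we fix a graded Lie subalgebra $\fh$ with $\grt\subset\fh\subset\fs$.

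\subsection{Initial forms}

In $\F\langle x, y\rangle$ set
\begin{align*}
A=x^{2}, \qquad B=y, \qquad C=[x, y].
\end{align*}
These elements freely generate an associative algebra $\cA$,
and any element of $\ff_{\F}$ of weight at least $2$ is a Lie polynomial in them \cite[\S 1]{ES}.
A word with $b$ letters $B$ and $a$ letters $A$ has \textit{bidegree} $(b, a)$.
We order the bidegrees lexicographically,
and denote by $\ini(w)$ the component of lowest bidegree of a non-zero element $w\in\cA$.

Let $d$ be the derivation of $\cA$ which sends $B$ to $C$ and kills $A$ and $C$.
Let $d'$ be the one which sends $C$ to $[A, B]$ and kills $A$ and $B$.
Then $d^{2}=0$ and $\ad x=d+d'$ on $\cA$. Hence
\begin{align}
\partial_{\psi}(A)=[A, \psi], \qquad \partial_{\psi}(B)=0, \qquad
\partial_{\psi}(C)=[B, d\psi]+[B, d'\psi].
\label{eq:partial-ABC}
\end{align}
The map $\psi\mapsto[B, d\psi]$ preserves the bidegree,
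while $\psi\mapsto[B, d'\psi]$ raises it by $(2, 1)$.
For $\chi\in\cA$ we therefore define a derivation $\delta_{\chi}$ of $\cA$ by
\begin{align*}
\delta_{\chi}(A)=[A, \chi], \qquad \delta_{\chi}(B)=0, \qquad \delta_{\chi}(C)=[B, d\chi],
\end{align*}
and put
\begin{align*}
S_{\chi}(w)=\delta_{\chi}(w)+\chi w, \qquad
\langle\chi, \eta\rangle=S_{\chi}(\eta)+S_{\eta}(\chi).
\end{align*}
If $\ini(\psi)$ and $\ini(w)$ have bidegrees $\beta$ and $\beta'$, then
\begin{align}
s_{\psi}(w)=S_{\ini(\psi)}(\ini(w))+(\hbox{terms of bidegree $>\beta+\beta'$}).
\label{eq:initial}
\end{align}

Denote by $\overline{\fh}_{k}$ the reduction modulo $2$ of $\fh_{k}\cap\ff_{\Z}$.
Let $\fk=\ini(\fh)$ be the span of the elements $\ini(\psi)$
with $0\not=\psi\in\overline{\fh}_{k}$ and $k\ge 3$.
It consists of Lie polynomials in $A, B, C$ and is graded by weight and bidegree.

\begin{lem}\label{lem:initial}
\begin{enumerate}
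\item We have $\dim_{\F}\fk_{k}=\dim_{\Q}\fh_{k}$ and $\langle\fk, \fk\rangle\subset\fk$.
\item Let $W$ be the span of the elements $S_{\chi_{1}}\cdots S_{\chi_{r}}(1)$
with $r\ge 0$ and $\chi_{i}\in\fk$. Then $\dim_{\F}W_{k}\le\dim_{\Q}U(\fh)_{k}$.
\end{enumerate}
\end{lem}

\begin{proof}
The lattice $\fh_{k}\cap\ff_{\Z}$ is saturated, so its reduction has dimension $\dim\fh_{k}$.
The space $\fk_{k}$ is the associated graded space of $\overline{\fh}_{k}$ for a finite filtration.
This gives the equality of dimensions.
It also shows that every non-zero element of $\fk$ of fixed weight and bidegree is an initial form.
The inclusion in (1) then follows from \eqref{eq:initial}.

Choose a basis of $W_{k}$ consisting of elements $S_{\ini(\psi_{1})}\cdots S_{\ini(\psi_{r})}(1)$,
and lift each $\psi_{i}$ to $\fh\cap\ff_{\Z}$.
By \eqref{eq:initial} the basis elements are the initial forms of the reductions of
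the polynomials $s_{\psi_{1}}\cdots s_{\psi_{r}}(1)$.
So these polynomials are linearly independent modulo $2$, and hence over $\Q$.
They belong to the image of $U(\fh)_{k}$ under its action on $1$, which proves (2).
\end{proof}

Set $H=\F\langle B, C\rangle$ and $g_{m}=(\ad C)^{m}(B)$ for $m\ge 0$.
The weight of $g_{m}$ is $2m+1$.
By Lazard elimination the free Lie algebra on $B$ and $C$ is $\F C\oplus L^{+}$,
where $L^{+}$ is free on $g_{0}, g_{1}, \ldots$.
Let $L\subset L^{+}$ be the Lie subalgebra generated by $g_{1}, g_{2}, \ldots$.
From the definition of $\rho$ and Witt's formula we get
\begin{align}
\sum_{m\ge 1}\rho^{-(2m+1)}=1, \qquad \dim L_{n}\sim\frac{\rho^{n}}{n} \quad (n\to\infty).
\label{eq:growth-L}
\end{align}
The products $wC^{j}$, where $w$ is a word in $g_{0}, g_{1}, \ldots$ and $j\ge 0$, form a basis of $H$.
Those in which $g_{0}$ does not occur span the subalgebra
\begin{align*}
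H_{0}=U(\F C\oplus L).
\end{align*}
In particular $L^{+}\cap H_{0}=L$.

The following theorem is the only place where the pentagon equation enters.

\begin{thm}[\cite{OpenAI, Willwacher, ES}]\label{thm:DD}
We have $\ini(\grt)=L$.
\end{thm}

Indeed, Propositions 2 and 3 of \cite{ES} give $\ini(\grt)\subset L$,
and the dimensions agree by Brown's theorem \cite{Brown}.
Consequently $L\subset\fk$, with equality only if $\fh=\grt$.

\subsection{Closed initial forms}

We say that $\chi\in\cA$ is \textit{closed} if $d\chi=0$.
In this case $\delta_{\chi}$ vanishes on $H$.
All elements of $L$ are closed.
The next two propositions show that, if $\fk\not=L$, then $\fk$ has closed elements outside $L$.

\begin{prop}\label{prop:closed}
Every element of $\fk$ of degree $a\ge 1$ in $A$ is closed.
\end{prop}

\begin{proof}
We may assume that the element is $\chi=\ini(\psi)$, of bidegree $(b, a)$,
where $\psi$ is the reduction of a homogeneous element of $\fs\cap\ff_{\Z}$.
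Take $\psi'$ in \eqref{eq:special} of the same weight. It is $2$-integral,
since otherwise a multiple of it would reduce to a non-zero element commuting with $x+y$, contrary to (F1).
Thus $\partial_{\psi}(x+y)=[x+y, \psi']$ holds over $\F$.
Since $(x+y)^{2}=C+A+B^{2}$, we obtain from \eqref{eq:partial-ABC} that
\begin{align*}
[A, \psi]+[B, d\psi]+[B, d'\psi]=[C+A+B^{2}, \psi'].
\end{align*}
The left hand side is $[B, d\chi]$ plus terms of bidegree greater than $(b, a)$.
If $\psi'\not=0$, the initial form of the right hand side is $[C, \ini(\psi')]$ by (F1).
Hence $[B, d\chi]=[C, P]$, where $P$ is $0$ or $\ini(\psi')$.

Set $Y=B\,d\chi+CP=d\chi\,B+PC$.
The two expressions show that $Y$ is unchanged when the first letter of each word is moved to the end.
No word of $Y$ begins with $A$, but every word of $Y$ contains $A$.
Therefore $Y=0$, and $d\chi=0$.
\end{proof}

\begin{prop}\label{prop:degree-zero}
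If $\fk\cap H\not=L$, then $\fk\cap H$ contains a closed homogeneous element which is not in $H_{0}$.
\end{prop}

\begin{proof}
Take a homogeneous $\chi\in\fk\cap H$ outside $L$. It lies in $L^{+}$.
Consider the derivation $D=\delta_{\chi}+\ad\chi$ of $H$.
We have $D(B)=[\chi, B]$ and $D(C)=d[\chi, B]$, so $D$ commutes with $d$.
For $g\in L$ we have $D(g)=\langle\chi, g\rangle$, which is thus a closed element of $\fk\cap L^{+}$.
It suffices to show that $D(g_{1})$ and $D(g_{2})$ do not both belong to $L$.

Suppose that they do. Grade $L^{+}$ by the degree in $g_{0}$, so that $L$ is the part of degree zero.
Put $c=D(C)\in L^{+}$.
From $D(g_{2})=[c, g_{1}]+[C, D(g_{1})]$ we get $[c, g_{1}]\in L$, and hence $c\in L$ by (F1).
Let $\chi_{m}$ be the component of $\chi$ of top degree $m\ge 1$. The component of degree $m+1$ of
\begin{align*}
D(g_{1})=[\,c+[C, \chi],\, g_{0}\,]+[\chi, g_{1}]
\end{align*}
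is $[E(\chi_{m}), g_{0}]$,
where $E$ is the derivation with $E(g_{0})=0$ and $E(g_{i})=g_{i+1}$ for $i\ge 1$.
By (F1) we find $E(\chi_{m})=0$.

Fix the length of a word in the $g_{i}$ and the positions of its letters $g_{0}$,
and encode the remaining letters $g_{i_{1}}, \ldots , g_{i_{r}}$ by $X_{1}^{i_{1}}\cdots X_{r}^{i_{r}}$.
Then $E$ acts as multiplication by $X_{1}+\cdots +X_{r}$, which is injective if $r\ge 1$.
So $\chi_{m}$ is a Lie polynomial in $g_{0}$ alone.
This is impossible because its weight is at least $3$.
\end{proof}


\section{The growth gap}\label{sec:gap}

In this section ``homogeneous'' refers to both the weight and the degree in $A$.

\subsection{Free families}

\begin{defn}
Let $(T_{i})$ be a family of operators, each of which is a non-empty product of
operators $S_{\chi}$ with homogeneous $\chi\in\fk$, and let $k_{i}$ be the weight of $T_{i}$.
The family is \textit{free} if, for each $r\ge 1$, the elements $T_{i_{1}}\cdots T_{i_{r}}(1)$
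are linearly independent. Its \textit{mass} is $\sum_{i}\rho^{-k_{i}}$.
\end{defn}

\begin{lem}\label{lem:criterion}
If there is a free family of mass greater than $1$, then \eqref{eq:gap} holds.
\end{lem}

\begin{proof}
We may assume that the family is finite, with mass $\sigma>1$ and weights at most $M$.
Choose $r$ with $\sigma^{r}>Mr$.
The $r$-tuples have at most $Mr$ different total weights.
So for some $e$ the number $N$ of $r$-tuples of total weight $e$ exceeds $\rho^{e}$.
Concatenating $n$ such tuples and using Lemma \ref{lem:initial} (2), we get $\dim U(\fh)_{ne}\ge N^{n}$.
The algebra $U(\fh)$ has no zero divisors.
It is non-zero in every weight at least $8$, because $\grt$ is non-zero in weights $3$ and $5$.
Hence $\dim U(\fh)_{k}\ge N^{\lfloor (k-8)/e\rfloor}$ for $k\ge 8$.
\end{proof}

We identify the part of $\cA$ of degree $a$ in $A$ with $H^{\otimes(a+1)}$ by
\begin{align*}
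h_{0}Ah_{1}\cdots Ah_{a}\longmapsto h_{0}\otimes h_{1}\otimes\cdots\otimes h_{a},
\end{align*}
and call the tensor factors \textit{slots}, numbered from $0$ to $a$.
The Lie algebra $L$ acts on each $H^{\otimes n}$ by
\begin{align*}
g\cdot(h_{0}\otimes\cdots\otimes h_{n-1})=
\sum_{i}h_{0}\otimes\cdots\otimes[g, h_{i}]\otimes\cdots\otimes h_{n-1}.
\end{align*}
For closed $\chi$ and $g\in L$ we have
$\langle g, \chi\rangle=\delta_{g}(\chi)+[g, \chi]=g\cdot\chi$.
By Proposition \ref{prop:closed}, the part of $\fk$ of degree $a\ge 1$ in $A$
is therefore an $L$-submodule of $H^{\otimes(a+1)}$.

Any $w\in\cA$ is uniquely written as $w=\sum_{j}A^{j}w_{(j)}$, where no word of $w_{(j)}$ begins with $A$.
If $w$ has degree $a$ in $A$, we call
\begin{align*}
\tau(w)=w_{(a)}\in H
\end{align*}
its \textit{tail}. The map $\tau: H^{\otimes(a+1)}\to H$ applies the augmentation to all slots but the last,
and it commutes with the action of $L$.

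Let $\chi\in\fk$ be closed.
Every word of $\chi$ contains $B$ or $C$, and $S_{\chi}$ commutes with left multiplication by $A$.
Since $\delta_{\chi}$ kills $B$ and $C$, it follows that
\begin{align}
(S_{\chi}(w))_{(n)}=\sum_{i+j=n}\chi_{(i)}w_{(j)}+\delta_{\chi}(w_{(n)}).
\label{eq:run}
\end{align}
In particular, for homogeneous $\chi$ and $w$,
\begin{align}
\tau(S_{\chi}(w))=\tau(\chi)\tau(w).
\label{eq:tail}
\end{align}

We now construct free families in two situations.

\begin{prop}\label{prop:outside}
If $\fk$ contains a closed homogeneous element $\eta$ with $\tau(\eta)\notin H_{0}$,
then there is a free family of infinite mass.
\end{prop}

\begin{proof}
For each word $u=g_{i_{1}}\cdots g_{i_{l}}$ in $g_{1}, g_{2}, \ldots$
put $T_{u}=S_{g_{i_{1}}}\cdots S_{g_{i_{l}}}S_{\eta}$.
The mass of this family is infinite by \eqref{eq:growth-L}.
Set $\theta=\tau(\eta)$. By \eqref{eq:tail} the tail of $T_{u_{1}}\cdots T_{u_{r}}(1)$
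is $u_{1}\theta\cdots u_{r}\theta$.

Order the basis elements $wC^{j}$ of $H$ first by the number of letters $g_{0}$ in $w$, then by $j$,
then by the length of $w$, and then lexicographically.
The product of $wC^{j}$ and $w'C^{j'}$ is $ww'C^{j+j'}$ plus terms
with a smaller power of $C$ and no more letters $g_{0}$.
So if $wC^{j}$ is the largest term of $\theta$, the largest term of $u_{1}\theta\cdots u_{r}\theta$ is
\begin{align*}
u_{1}w\,u_{2}w\cdots u_{r}w\,C^{rj}.
\end{align*}
The word $w$ contains $g_{0}$, since $\theta\notin H_{0}$, while the words $u_{i}$ do not.
Hence this term determines $u_{1}, \ldots , u_{r}$, and the family is free.
\end{proof}

Order the words in $B$ and $C$ of a given weight lexicographically,
and denote by $\widehat{g}$ the largest word of a non-zero element $g\in L_{n}$.
We fix a basis $\mathcal{B}_{n}$ of $L_{n}$ on which $g\mapsto\widehat{g}$ is injective.
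Two words commute only if they are powers of a common word. Hence
\begin{align}
\#\{g\in\mathcal{B}_{n}\,|\,\widehat{g}h\not=h\widehat{g}\}\ge\dim L_{n}-1
\label{eq:noncommuting}
\end{align}
for every non-empty word $h$.

\begin{prop}\label{prop:zero-tail}
If $\fk$ contains a non-zero homogeneous element $\eta$ with $\tau(\eta)=0$,
then there is a free family of infinite mass.
\end{prop}

\begin{proof}
The degree $a$ of $\eta$ in $A$ is positive.
Let $l$ be the largest index with $\eta_{(l)}\not=0$, and put $v=\eta_{(l)}$.
We have $l\ge 1$ by (F2), and $l<a$ by assumption.
Thus every word of $v$ contains $A$ and has a non-empty slot $0$.

On the words in $A, B, C$ of given weight and degree in $A$ we use the following order.
First compare the sequences of the weights of the slots lexicographically,
and then compare the slots themselves from left to right.
This order is compatible with multiplication.
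Write the largest word of $v$ as $hv'$, where $h$ is its slot $0$.
Let $g\in\mathcal{B}_{n}$ satisfy $\widehat{g}h\not=h\widehat{g}$.
The action of $g$ on the slots other than slot $0$ does not change the weight of slot $0$.
So the largest word of $g\cdot v$ is $h_{g}v'$, where $h_{g}=\max\{\widehat{g}h, h\widehat{g}\}$.
The map $g\mapsto h_{g}$ is at most two to one.
By \eqref{eq:noncommuting} we can choose, for each $n$, at least $(\dim L_{n}-1)/2$ such elements $g$
with distinct words $h_{g}$.

For the chosen $g$ put $T_{g}=S_{g\cdot\eta}$. The mass is infinite by \eqref{eq:growth-L}.
We have $(g\cdot\eta)_{(j)}=g\cdot\eta_{(j)}$ for all $j$.
Since $l\ge 1$, induction on $r$ using \eqref{eq:run} shows that
$(T_{f_{1}}\cdots T_{f_{r}}(1))_{(n)}$ vanishes for $n>rl$ and equals
\begin{align*}
(f_{1}\cdot v)(f_{2}\cdot v)\cdots(f_{r}\cdot v)
\end{align*}
for $n=rl$. The largest word of this product is $h_{f_{1}}v'\cdots h_{f_{r}}v'$.
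It determines $f_{1}, \ldots , f_{r}$, because $v'$ contains $A$ and the words $h_{f_{i}}$ do not.
\end{proof}

\subsection{Orders and orbits}

It remains to exclude the possibility that all tails are non-zero elements of $H_{0}$.
We do so by comparing the size of the $L$-module generated by an element with that generated by its tail.
For a space $X$ graded by weight, set
\begin{align*}
\mu_{K}(X)=\sum_{k\le K}\rho^{-k}\dim X_{k}.
\end{align*}

\begin{lem}\label{lem:orbit}
Let $v\in H^{\otimes n}$ have weight $N$, and suppose that one of its monomials
has at least $p\ge 1$ non-empty slots.
\begin{enumerate}
\item There is $c>0$ such that $\mu_{K}(U(L)\cdot v)\ge c(\log K)^{p}$ for large $K$.
\item There are homogeneous $f_{1}, \ldots , f_{p}\in L$ such that $f_{1}\cdots f_{p}\cdot v$
has a monomial with $p$ slots of weight greater than $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v'$ be a non-zero component of $v$ in which the slots have fixed weights $e_{i}$,
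with $e_{i_{1}}, \ldots , e_{i_{p}}$ positive for distinct $i_{1}, \ldots , i_{p}$.
For a sequence $\mathbf{n}=(n_{1}>\cdots >n_{p})$ of positive multiples of $N+1$,
let $\pi_{\mathbf{n}}$ be the projection onto the monomials in which
slot $i_{j}$ has weight $e_{i_{j}}+n_{j}$ for each $j$, and every other slot $i$ has weight $e_{i}$.

Let $f_{j}\in\mathcal{B}_{n_{j}}$.
A term of $f_{1}\cdots f_{p}\cdot v$ has $p$ slots of weight greater than $N$
only if the $f_{j}$ act on distinct slots.
Division of the slot weights by $N+1$ then tells which $n_{j}$ was added to which slot,
and from which component of $v$ the term comes.
Hence $\pi_{\mathbf{n}'}$ kills $f_{1}\cdots f_{p}\cdot v$ for $\mathbf{n}'\not=\mathbf{n}$,
while its image under $\pi_{\mathbf{n}}$ is obtained from $v'$ by applying $\ad f_{j}$ to slot $i_{j}$ for each $j$.

Compare monomials slot by slot, and let $h_{j}$ be slot $i_{j}$ of the largest monomial of $v'$.
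Assume that $\widehat{f_{j}}h_{j}\not=h_{j}\widehat{f_{j}}$ for all $j$.
Then the image under $\pi_{\mathbf{n}}$ is non-zero, and its largest monomial arises by replacing each $h_{j}$
with $\max\{\widehat{f_{j}}h_{j}, h_{j}\widehat{f_{j}}\}$.
By \eqref{eq:noncommuting} this proves (2).
It also shows that, when the $n_{j}$ are large, each $\mathbf{n}$ contributes at least
$\prod_{j}(\dim L_{n_{j}}-1)/2$ elements of weight $N+n_{1}+\cdots +n_{p}$,
and that all these elements are linearly independent.
Summing over the $\mathbf{n}$ with $n_{1}\le(K-N)/p$ and using \eqref{eq:growth-L}, we obtain (1).
\end{proof}

Regard $H$ as a Hopf algebra in which $B$ and $C$ are primitive,
and $H^{\otimes n}$ as a tensor product of Hopf algebras.
Let $\bD_{p}$ be the iterated coproduct with $p$ factors,
followed by the projection of each factor onto its part of positive weight.
The \textit{order} $\ord(v)$ of a non-zero element $v\in H^{\otimes n}$ of positive weight is
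the largest $p$ such that $\bD_{p}(v)\not=0$.
The maps $\bD_{p}$ commute with the action of $L$ and with graded coalgebra maps, in particular with $\tau$.
So neither of these operations raises the order.

If $\ord(v)\le p$, then coassociativity shows that $\bD_{p}(v)$ is a sum of tensor products of primitive elements.
A primitive element of $H^{\otimes n}$ is a sum of primitive elements of the single slots.
If moreover $\ord(w)\le q$, the multiplicativity of the coproduct gives $\ord(vw)\le p+q$ and
\begin{align}
\bD_{p+q}(vw)=\hbox{the shuffle product of $\bD_{p}(v)$ and $\bD_{q}(w)$}.
\label{eq:shuffle}
\end{align}
In particular $\bD_{p+q}([v, w])=0$.

\begin{lem}\label{lem:small}
Let $X\subset H_{0}$ be a graded subspace of positive weights whose elements have order at most $q$.
Then $\mu_{K}(X)=O((\log K)^{q})$.
\end{lem}

\begin{proof}
The space $\mathcal{P}$ of primitive elements of $H_{0}$ is spanned by the powers $e^{2^{j}}$,
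where $j\ge 0$ and $e$ runs through a homogeneous basis of $\F C\oplus L$ (see \cite{MM}).
So $\mu_{K}(\mathcal{P})=O(\log K)$ by \eqref{eq:growth-L}.
The map $\bD_{p}$ embeds the elements of order at most $p$, modulo those of smaller order,
into $\mathcal{P}^{\otimes p}$.
Hence $\mu_{K}(X)\le\sum_{p=1}^{q}\mu_{K}(\mathcal{P})^{p}$.
\end{proof}

\begin{prop}\label{prop:irregular}
If $\fk\not\subset H$, then $\fk$ contains a non-zero homogeneous element $\eta$ of positive degree in $A$
such that $\tau(\eta)=0$ or $\tau(\eta)\notin H_{0}$.
\end{prop}

\begin{proof}
Assume the contrary. We first show that
\begin{align}
\ord(\tau(\chi))=\ord(\chi)
\label{eq:same-order}
\end{align}
for every non-zero homogeneous $\chi\in\fk$ of degree $a\ge 1$ in $A$.
Put $p=\ord(\chi)$ and $q=\ord(\tau(\chi))\le p$.
Lemma \ref{lem:orbit} (1) applied to $\bD_{p}(\chi)\in H^{\otimes p(a+1)}$ gives
$\mu_{K}(U(L)\cdot\chi)\ge c(\log K)^{p}$, where weights are taken in $H^{\otimes(a+1)}$.
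By our assumption $\tau$ embeds $U(L)\cdot\chi$ into $H_{0}$,
and the elements of the image have order at most $q$.
Lemma \ref{lem:small} now forces $q=p$.

Fix such an element $\chi$, and let $N$ be its weight in $H^{\otimes(a+1)}$.
Apply Lemma \ref{lem:orbit} (2) to $\bD_{p}(\tau(\chi))\in H^{\otimes p}$,
and set $\chi'=f_{1}\cdots f_{p}\cdot\chi\in\fk$.
Then $\ord(\chi')=p$, and the part $\Theta$ of $\bD_{p}(\tau(\chi'))$
in which all $p$ factors have weight greater than $N$ is not zero. Put
\begin{align*}
\eta=\langle\chi, \chi'\rangle=S_{\chi}(\chi')+S_{\chi'}(\chi)\in\fk\cap H^{\otimes(2a+1)}.
\end{align*}
By \eqref{eq:tail} we have $\tau(\eta)=[\tau(\chi), \tau(\chi')]$, so $\bD_{2p}(\tau(\eta))=0$.
We will show that $\bD_{2p}(\eta)\not=0$, which contradicts \eqref{eq:same-order}.

Since $\chi$ is closed, $S_{\chi}(\chi')$ is the sum of the $2a+1$ terms obtained by inserting $\chi$
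at the left end of slot $i$ of $\chi'$ for $0\le i\le a$, or at the right end of slot $i$ for $0\le i<a$.
Each term is a product in the algebra $H^{\otimes(2a+1)}$ of a copy of $\chi$ and a copy of $\chi'$.
The copy of $\chi$ occupies the slots $i, \ldots , i+a$. That of $\chi'$ occupies the slots
\begin{align*}
0, \ldots , i-1,\ i+a, \ldots , 2a \qquad \hbox{or} \qquad 0, \ldots , i,\ i+a+1, \ldots , 2a
\end{align*}
for the left end and the right end, respectively.
The same description applies to $S_{\chi'}(\chi)$ with the roles exchanged.

We compute $\bD_{2p}(\eta)$ by \eqref{eq:shuffle}, and keep the part in which
each of the last $p$ factors lies in slot $2a$ and has weight greater than $N$.
These factors must come from $\chi'$, and the first $p$ factors from $\chi$.
Put $Y=\bD_{p}(\chi)$.
In $S_{\chi}(\chi')$ the two insertions into slot $i<a$ give equal contributions and cancel,
so that only $i=a$ remains.
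In $S_{\chi'}(\chi)$ the copy of $\chi'$ reaches slot $2a$ only for $i=a$.
Hence the part in question is
\begin{align*}
(\iota(Y)+\iota'(Y))\otimes\Theta,
\end{align*}
where $\iota$ moves the slots $0, \ldots , a$ of each factor to $a, \ldots , 2a$,
and $\iota'$ moves them to $0, \ldots , a-1, 2a$.

Suppose that $\iota(Y)=\iota'(Y)$.
Since $\iota(Y)$ does not involve the slots $0, \ldots , a-1$, all factors of $Y$ lie in the last slot.
Let $m: H^{\otimes(a+1)}\to H$ be the multiplication, which is a coalgebra map.
It is injective on the last slot, so $\bD_{p}(m(\chi))=m^{\otimes p}(Y)\not=0$.
But $m$ is the substitution $A=1$, and it kills the Lie polynomial $\chi$.
This contradiction shows that $\bD_{2p}(\eta)\not=0$.
\end{proof}

\subsection{The growth gap for special derivations}

Combining the above propositions, we arrive at the main theorem.

\begin{thm}\label{thm:gap}
Let $\fh$ be a graded Lie algebra with $\grt\subsetneq\fh\subset\fs$. Then
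\begin{align*}
\liminf_{k\to\infty}\,(\dim U(\fh)_{k})^{1/k}>\rho, \qquad
\limsup_{k\to\infty}\,(\dim\fh_{k})^{1/k}>\rho.
\end{align*}
\end{thm}

\begin{proof}
By Lemma \ref{lem:initial} and Theorem \ref{thm:DD} we have $L\subsetneq\fk$.
If $\fk\subset H$, Proposition \ref{prop:degree-zero} gives an element
to which Proposition \ref{prop:outside} applies.
Otherwise Proposition \ref{prop:irregular} gives an element, closed by Proposition \ref{prop:closed},
to which Proposition \ref{prop:outside} or Proposition \ref{prop:zero-tail} applies.
In each case Lemma \ref{lem:criterion} yields the first inequality.

The Hilbert series of $U(\fh)$ is $\prod_{k}(1-t^{k})^{-\dim\fh_{k}}$.
For $0<t<1$ it converges if and only if $\sum_{k}(\dim\fh_{k})t^{k}$ does.
So the second inequality follows from the first.
\end{proof}

\begin{cor}
The Lie algebra $\grt$ is its own normalizer in $\fs$.
\end{cor}

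\begin{proof}
The normalizer is graded. If a homogeneous $\psi$ belongs to it,
then $\grt+\Q\psi$ is a graded Lie algebra of growth rate $\rho$.
By Theorem \ref{thm:gap} it equals $\grt$.
\end{proof}


\section{Applications}\label{sec:appl}

\subsection{Double shuffle relations}

By Racinet's theorem \cite{Racinet}, the solutions to the double shuffle relations
with a given value of $\zeta(2)$ form a torsor under the pro-unipotent group with Lie algebra $\dmr$,
and $\Zf$ is isomorphic to the tensor product of $\Q[\zeta(2)]$ and the graded dual of $U(\dmr)$.
Thus
\begin{align}
\sum_{k\ge 0}(\dim\Zf_{k})\,t^{k}=\frac{1}{1-t^{2}}\sum_{k\ge 0}(\dim U(\dmr)_{k})\,t^{k}.
\label{eq:Racinet}
\end{align}

\begin{thm}\label{thm:dichotomy}
Exactly one of the following statements is true.
\begin{enumerate}
\item We have $\dmr=\grt$, and the map $\Zf\to\Zm$ is an isomorphism.
\item There is $\rho'>\rho$ such that $\dim\Zf_{k}\ge(\rho')^{k}$ for all sufficiently large $k$.
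\end{enumerate}
\end{thm}

\begin{proof}
If $\dmr=\grt$, then $\dim(\dmr)_{k}=\dim L_{k}$ by Theorem \ref{thm:DD}.
The right hand side of \eqref{eq:Racinet} is then
\begin{align*}
\frac{1}{1-t^{2}}\left(1-\frac{t^{3}}{1-t^{2}}\right)^{-1}=\frac{1}{1-t^{2}-t^{3}}.
\end{align*}
So the surjection $\Zf\to\Zm$ is bijective by \cite{Brown}, and (2) fails.
If $\dmr\not=\grt$, then (2) follows from \eqref{eq:chain}, Theorem \ref{thm:gap} and \eqref{eq:Racinet}.
\end{proof}

The extended double shuffle relations of weight $k$ can be written as
a linear system with integer coefficients in the $2^{k-2}$ MZVs of that weight.

\begin{cor}
Suppose that for every $\varepsilon>0$ there are infinitely many $k$ such that this system
has corank at most $(\rho+\varepsilon)^{k}$, over $\Q$ or modulo some prime which may depend on $k$.
Then \eqref{eq:IKZ} holds in every weight.
In particular every relation among motivic MZVs, including the duality relation,
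then follows from the extended double shuffle relations.
\end{cor}

\begin{proof}
Each of these coranks is at least $\dim\Zf_{k}$, so Theorem \ref{thm:dichotomy} (2) is excluded.
\end{proof}

\subsection{The Kashiwara--Vergne Lie algebra}

The same argument applies to the third term of \eqref{eq:chain}.

\begin{cor}
The conjecture $\krv=\grt$ of Alekseev and Torossian is equivalent to the inequality
\begin{align*}
\limsup_{k\to\infty}\,(\dim(\krv)_{k})^{1/k}\le\rho.
\end{align*}
\end{cor}

\begin{proof}
The conjecture implies the inequality by Theorem \ref{thm:DD} and \eqref{eq:growth-L}.
The converse is Theorem \ref{thm:gap} with $\fh=\krv$.
\end{proof}


\end{document}
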